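\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ov}{\overline}
\newcommand{\lb}{\overline{\mathcal L}}
\newcommand{\mb}{\overline{\mathcal M}}
\newcommand{\nb}{\overline{\mathcal N}}
\newcommand{\ab}{\overline{\mathcal A}}
\newcommand{\bb}{\overline{\mathcal B}}
\newcommand{\qb}{\overline{\mathcal Q}}
\newcommand{\wb}{\overline{\omega}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CC}{\mathbb C}
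\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\hhat}{\widehat h^0}
\newcommand{\chat}{\widehat\chi}
\newcommand{\deghat}{\widehat{\deg}\,}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Finiteness and Riemann--Roch Inequalities\\ for Polarized Arithmetic Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

We show that a polarized arithmetic variety is determined, up to finitely many possibilities, by bounds for its two leading intersection numbers and those of its generic fiber. The same numbers control the error in the arithmetic Hilbert--Samuel formula from both sides. These are arithmetic versions, in every dimension, of theorems of Matsusaka \cite{Ma} and Koll\'ar--Matsusaka \cite{KM}.

The starting point is the work of Yuan--Zhang \cite{YZ1,YZ2} and Chen \cite{Ch}. They bound the number of small sections of a hermitian line bundle from above in terms of its volume, and \cite{YZ2} compares its geometric bound with the upper half of the Koll\'ar--Matsusaka inequality. Boundedness requires the other half: one has to \emph{produce} small sections of bounded degree from intersection numbers alone. Most of this paper is devoted to that problem.

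\subsection{Boundedness}

Let $L$ be an ample line bundle on a smooth complex projective variety $X$ of dimension $n$. By \cite{KM},
$$
\Bigl|h^0(mL)-\frac{m^n}{n!}L^n\Bigr|\le Cm^{n-1},
$$
where $C$ depends only on $n$, $L^n$ and $\omega_X\cdot L^{n-1}$. Together with \cite{Ma}, this shows that the pairs $(X,L)$ with these numbers bounded form a bounded family. Here and below, tensor products are written additively.

Let $K$ be a number field with discriminant $d_K$. A \emph{polarized arithmetic variety} of relative dimension $n\ge1$ over $O_K$ is a pair $(\CX,\lb)$ as follows.
\begin{itemize}
\item $\CX$ is a normal scheme, projective and flat over $O_K$. Its generic fiber $X$ is smooth and geometrically connected of dimension $n$.
\item $\lb$ is an ample line bundle $\CL$ on $\CX$ with a smooth, conjugation invariant metric of positive curvature. Its generic fiber is denoted by $L$.
\item $\lb$ is nef, that is, $h_{\lb}(x)\ge0$ for all $x\in X(\ov\QQ)$.
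\end{itemize}

Let $\omega$ be the canonical sheaf of $\CX$ over $O_K$. It is reflexive of rank one, and $a\omega+b\CL$ denotes the reflexive hull of the tensor product. At an infinite place $v$, the probability measure $\mu_v=c_1(\lb)^n/L^n$ on $X_v(\CC)$ defines a metric on $\omega$ by $|\alpha|^2\mu_v=i^{n^2}\alpha\wedge\ov\alpha$. We write $|s|$ for the resulting pointwise norm of a section of $a\omega+b\CL$. For any nonzero rational section $\alpha$ of $\omega$, put
$$
\wb\cdot\lb^n=\lb^n\cdot\dv(\alpha)-\int_{\CX(\CC)}\log|\alpha|\,c_1(\lb)^n .
$$
Up to normalization, this number and $\lb^{n+1}$ are the two terms of Odaka's modular height \cite{Od}.

Denote by $\CP(n,c)$ the class of polarized arithmetic varieties of relative dimension $n$, over all number fields $K$, such that
$$
[K:\QQ]\,L^n\le c,\qquad \omega_X\cdot L^{n-1}\le c,
$$
$$
\lb^{n+1}\le c,\qquad \wb\cdot\lb^n+L^n\log|d_K|\le c .
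$$
The last expression is the intersection of $\lb^n$ with the canonical sheaf of $\CX$ over $\ZZ$.

\begin{theorem}\label{finite}
For every $n$ and $c$, the members of $\CP(n,c)$ give only finitely many isomorphism classes of pairs $(\CX,\CL)$. In particular, there is an integer $m_0(n,c)$ such that $m\CL$ is very ample on $\CX$ for all $m\ge m_0(n,c)$.
\end{theorem}

For $n=0$ the corresponding statement is the Hermite--Minkowski theorem. The closest earlier results concern generic fibers of abelian varieties and curves: the Northcott property of the Faltings height \cite{Fa}, and its comparison with $\wb^2$ in \cite{Bo,YZ1}. Theorem \ref{finite} applies to the integral models. It assumes no stability, nothing on the Kodaira dimension, and nothing on the primes of bad reduction.

The bound on the canonical class cannot be omitted, as $\PP^n_{O_K}$ for quadratic $K$ shows. Neither can nefness: on a curve of genus at least two, scaling the metric makes both arithmetic intersection numbers as negative as we like.

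The second theorem is the two-sided Riemann--Roch inequality. Put
$$
\hhat(\omega+m\lb)=\log\#\Bigl\{s\in H^0(\CX,\omega+m\CL):\ \int|s|^2d\mu_v\le1\text{ for all }v\mid\infty\Bigr\}.
$$
The integral is the square of the canonical $L^2$-norm of an $mL$-valued $n$-form.

\begin{theorem}\label{RR}
There is a constant $C=C(n,c)$ such that, for every $(\CX,\lb)$ in $\CP(n,c)$ and every $m\ge2$,
$$
\Bigl|\hhat(\omega+m\lb)-\frac{m^{n+1}}{(n+1)!}\lb^{n+1}\Bigr|\le C\,m^n\log m .
$$
\end{theorem}

For a single $(\CX,\lb)$, an error of this order is due to Gillet--Soul\'e \cite{GS}. The uniform bounds of \cite{YZ2,Ch} are upper bounds. Uniform lower bounds such as those of \cite{DP,Li} concern a variety in a given projective space and involve the height of that embedding. In Theorem \ref{RR} no embedding is given, and the metric enters only through two real numbers.

Unlike the constants of \cite{YZ2}, ours are not explicit. We also use integral norms on adjoint bundles, and claim nothing for supremum norms.

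\subsection{Small sections}

Both theorems come from the following result, which is uniform in the number field. Put
$$
E=\frac{\lb^{n+1}+\max\{\wb\cdot\lb^n,0\}}{[K:\QQ]} .
$$

\begin{theorem}\label{small}
Given $n,d,m\ge1$ and $\varepsilon>0$, there is a constant $C$ with the following property. Let $(\CX,\lb)$ be a polarized arithmetic variety of relative dimension $n$ over any $O_K$. Assume that $L^n\le d$, that $\omega_X\cdot L^{n-1}\le d$, and that $2\omega_X+mL$ is very ample. Then $H^0(\CX,2\omega+m\CL)\otimes_{O_K}\ov\ZZ$ contains a basis $\sigma_0,\dots,\sigma_R$ of $H^0(X_{\ov\QQ},2\omega_X+mL)$ with
$$
\log\int|\sigma_i|\,d\mu_v\le\varepsilon E+C
$$
for all $i$ and all infinite places $v$.
\end{theorem}

Very ampleness holds for all $m\ge2+\binom{3n+1}{n}$ by Demailly \cite{De2}. The proof also shows that the embedding given by the $\sigma_i$ has height at most $C(E+1)$. It thus supplies an auxiliary polarization controlled by the two leading intersection numbers, an arithmetic counterpart of what \cite{YZ2} asks about its invariant $\varepsilon(L)$. For $n=1$, a related source of small adjoint sections is Soul\'e's vanishing theorem \cite{So}.

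\subsection{Ideas of proofs}

\subsubsection*{A contraction}

Absorb $m$ into $L$. Suppose that $2\omega+\CL$ has a basis of integral sections of size $e^t$. We construct another of size roughly $e^{t/2}$, in three steps.
\begin{itemize}
\item[(1)] The given basis and the metric of $\lb$ define a Bergman metric on a fixed multiple of $\omega_X+L$. An extension theorem at every place shows that it is nef up to a constant. This replaces the arbitrary model and metric by data of bounded complexity.
\item[(2)] Nef data of bounded complexity admit a nearly small section $s$ of $r(\omega_X+L)$, with $r$ bounded, whose divisor has small multiplicities. The telescoping argument behind the upper bounds of \cite{YZ2} is used here.
\item[(3)] Sections of $2\omega_X+L$ give canonical forms on the cover $y^r=s$. These covers vary in a bounded family, and positivity of its Hodge bundle gives the new basis.
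\end{itemize}
The losses are arbitrarily small multiples of $t+E$, plus constants. Hence the least possible $t$ is at most $\varepsilon E+C$.

\subsubsection*{Earlier ideas}

The self-improving inequality is modeled on Viehweg's treatment of pluricanonical direct images \cite{Vi}. Step (1) is an adelic form of Demailly approximation \cite{De1}. At finite places it rests on Bhatt's vanishing theorem \cite{Bh}, used to lift sections in the spirit of \cite{B+,HLS}; see \cite{St} for an earlier non-archimedean extension theorem on the disc. The estimate of forms by logarithmic differentials in step (3) follows an idea of Temkin \cite{Te}. The convexity argument in Theorem \ref{RR} is that of Berndtsson \cite{Be} and Berman--Freixas \cite{BF}.

\section{Small sections}

This section proves Theorem \ref{small}. After the preliminaries in \S\ref{prelim}, the three steps are carried out in \S\S\ref{ext}--\ref{direct} and combined in \S\ref{proofsmall}.

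\subsection{Notation and preliminary results}\label{prelim}

\emph{From now on, arithmetic degrees, arithmetic intersection numbers, $\hhat$ and the Euler characteristic $\chat$ are divided by $[K:\QQ]$.} Absolute values $|\cdot|_v$ extend the usual ones of $\QQ$, and $\sum_v$ is the sum with weights $[K_v:\QQ_v]/[K:\QQ]$. In this section we enlarge $K$ whenever convenient. The letter $C$ denotes constants that may change from line to line. We write $\ab(t)$ for $\ab$ with its metric multiplied by $e^{-t}$, and use roman letters for generic fibers. Line bundles on different models are intersected on a common model.

\subsubsection*{Heights}

A hermitian $O_K$-lattice $\ov V$ defines a norm on each $V\otimes\ov K_v$, and a Fubini--Study metric on $\CO(1)$ over the space $\PP(V)$ of rank one quotients. A hermitian line bundle on a model of $X$ defines supremum norms on its sections at all places. In both cases we put $\hgt(s)=\sum_v\log\|s\|_v$. We use the following standard facts.

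\begin{itemize}
\item[(A)] If $\hgt(s)<t$, some multiple of $s$ by $\ov\QQ^*$ has norm at most $1$ at all finite places and at most $e^t$ at all infinite places. (Apply Minkowski's theorem to a high tensor power of the line spanned by $s$, and take a root.)

\item[(B)] If $\ov V$ has rank $r$, then $V_{\ov\QQ}$ has a basis with $\sum_i\hgt(s_i)\le-\deghat\ov V+C_r$. This is the absolute Siegel lemma \cite{RT,Zh}. If every nonzero vector of $V^\vee_{\ov\QQ}$ has height at least $-t$, then $\hgt(s_i)\le t+C_r$ for all $i$, as one sees from the wedge product of the other $r-1$ vectors.

\item[(C)] Intersection numbers of nef hermitian line bundles are nonnegative, and remain so if one factor is only effective, that is, has a nonzero integral section of norm at most one. If $\bb$ is nef and $s\ne0$ is a section of $A$ on $X$, then the closure of its divisor satisfies
$$
0\le\bb^n\cdot\ov{\dv(s)}\le\ab\cdot\bb^n+B^n\hgt(s).
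$$
See \cite{Mo}.

\item[(D)] Let $X\subset\PP(V)$ have Chow form $F(u_0,\dots,u_n)$, where $u_i\in V$. Take $n+1$ hermitian lattices in $V$, with unit balls $B_{i,v}\subset V\otimes\ov K_v$ and Fubini--Study bundles $\nb_i$ on $X$. Then
$$
\nb_0\cdots\nb_n=\sum_v\log\sup_{u_i\in B_{i,v}}|F(u_0,\dots,u_n)|_v+O(1),
$$
where the error depends only on $\dim V$ and $\deg X$ \cite[\S4.3]{BGS}.

\item[(E)] Let $h_T\ge0$ be the height given by a projective embedding of a quasi-projective variety $T$. If $\varphi:T\to\PP^k$ is quasi-finite, then $h_T\le C(h\circ\varphi+1)$. This follows from \cite{Si} by noetherian induction. In particular, in bounded degree, the height of the Hilbert point of a smooth variety, or of a smooth variety with a divisor, is linearly bounded by the heights of the Chow forms.
\end{itemize}

\subsubsection*{Numerical inequalities}

Let $(\CX,\lb)$ be a polarized arithmetic variety.

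\begin{lemma}\label{dom}
If $\ab$ is nef on a model of $X$ and $A$ is ample, then
$$
\ab^{n+1}\le(n+1)\frac{A^n}{L^n}\,\ab\cdot\lb^n .
$$
\end{lemma}

\begin{proof}
If $t<\ab^{n+1}/((n+1)A^n)$, then $\ab(-t)^{n+1}>0$. By the arithmetic Hilbert--Samuel formula \cite{Zh}, a multiple of $\ab(-t)$ is effective. Hence $\ab\cdot\lb^n\ge tL^n$.
\end{proof}

\begin{lemma}\label{jensen}
Let $W\ne0$ be a submodule of $H^0(\CX,a\omega+b\CL)$. Let $\qb$ be the pull-back of $\CO(1)$ to a birational model on which $\CX\dashrightarrow\PP(W)$ is a morphism, with a continuous metric. Write this metric as $\|s\|=|s|/\gamma$ for $s\in W$. Then
$$
\qb\cdot\lb^n\le(a\wb+b\lb)\cdot\lb^n+L^n\sum_{v\mid\infty}\int\log\gamma\,d\mu_v .
$$
\end{lemma}

\begin{proof}
Compute both intersection numbers with one nonzero $s\in W$. The right side minus the left side is the height of the fixed divisor of $W$, which is nonnegative.
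\end{proof}

The next lemma is a variant of the telescoping argument of \cite{YZ2}.

\begin{lemma}\label{tele}
Let $s_1,\dots,s_p$ be linearly independent sections of a line bundle on $X$, and let $\lambda_1\ge\dots\ge\lambda_p\ge0$. Let $\qb$ be the pull-back of $\CO(1)$ by $(s_1:\dots:s_p)$ to a birational model of $\CX$, with the metric for which $\max_ie^{\lambda_i}\|s_i\|=1$ everywhere. Then $\qb$ is nef. If $\bb$ is nef and $B$ is very ample on $X$, then
$$
(n+1)!\sum_i\lambda_i\le(\qb+n\bb)^{n+1}.
$$
\end{lemma}

\begin{proof}
Define $\qb_i$ in the same way from $s_1,\dots,s_i$ and the weights $\lambda_k-\lambda_i$. Put $\lambda_{p+1}=0$ and $\qb_{p+1}=\qb$. These bundles are semipositive and generated by sections of norm at most one, so they are nef. Moreover $\qb_{i+1}-\qb_i(\lambda_i-\lambda_{i+1})$ is effective. Thus
$$
(\qb_{i+1}+n\bb)^{n+1}\ge(\qb_i+n\bb)^{n+1}+(n+1)(\lambda_i-\lambda_{i+1})(Q_i+nB)^n .
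$$
After summing, it remains to show that $(Q_i+nB)^n\ge n!\,i$.

At a general point take local coordinates $b_k/b_0$ with $b_k\in H^0(B)$, and use the lexicographic valuation. The span of $s_1,\dots,s_i$ takes $i$ distinct values $\alpha\in\ZZ^n$. The Okounkov body of $Q_i+nB$ contains $\alpha$ and all $\alpha+ne_k$, hence the cube $\alpha+[0,1]^n$. Its volume is $(Q_i+nB)^n/n!$ by \cite{LM}, and the claim follows.
\end{proof}

\subsection{Extension from a point}\label{ext}

\subsubsection*{Finite places}

Let $O$ be the ring of integers of a finite extension of $\QQ_p$, with uniformizer $\varpi$. Let $\CY$ be integral, projective and flat of relative dimension $n$ over $O$, with smooth generic fiber $Y$. Its dualizing sheaf commutes with flat base change and satisfies
\begin{equation}\label{dual}
H^0(\CY,\omega_\CY+\CB)=\mathrm{Hom}_O(H^n(\CY,-\CB),O)
\end{equation}
for every line bundle $\CB$.

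Suppose that $\CB$ is semiample and big. Bhatt's theorem \cite[\S1.2]{Bh} says that, for $i<n$ and $k\ge1$, the group $H^i(\CY\otimes O/p^k,-\CB)$ is killed by pull-back to some finite surjective cover. Apply it to all finite covers of $\CY$. On the absolute integral closure $\CY^+$ we obtain
\begin{equation}\label{bhatt}
H^i\bigl(\CY^+,(-\CB)\otimes\QQ_p/\ZZ_p\bigr)=0\qquad(i<n).
\end{equation}

\begin{lemma}\label{padic}
Let $\CA$ be semiample and big, and let $\CM$ be semiample. Let $x\in\CY(O)$, and let $e$ generate $x^*\CA$. Suppose that $y_1,\dots,y_n\in H^0(\CY,\CM)$ vanish along $x$ and have independent differentials at the point $x$ of $Y$. Then some $w\in H^0(\CY,\omega_\CY+\CA+n\CM)$ takes the value $e\otimes dy_1\wedge\dots\wedge dy_n$ at this point.
\end{lemma}

\begin{proof}
Put $\ell(w)=w(x)/(e\otimes dy_1\wedge\dots\wedge dy_n)$. If the lemma fails, then $\ell$ takes values in $\varpi O$. By \eqref{dual}, the class $\varpi^{-1}\ell\in H^n(Y,-A-nM)$ then comes from $H^n(\CY,-\CA-n\CM)$.

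Let $\CK$ be the Koszul complex of $y_1,\dots,y_n$ twisted by $-\CA$. Its term in degree $-j$ is a sum of copies of $-\CA-j\CM$. Projection to degree $-n$ gives a map
$$
\mathbb H^0(\CK)\longrightarrow H^n(-\CA-n\CM).
$$
On $\CY^+$, with coefficients in $\QQ_p/\ZZ_p$, this map is injective. Indeed, the other terms of $\CK$ contribute $H^j$ of $-\CA-j\CM$ with $j<n$, and these groups vanish by \eqref{bhatt}.

The point $x$ is an isolated reduced zero of the $y_i$ on $Y$. Hence the fiber of $-A$ at $x$ is a direct summand of $\CK|_Y$ in the derived category. Let $\xi\in\mathbb H^0(Y,\CK)$ be the element $\varpi^{-1}e^{-1}$ of this summand. By the description of Serre duality by residues, $\xi$ maps to $\pm\varpi^{-1}\ell$. That class is integral, so $\xi$ maps to zero in $\mathbb H^0(\CY^+,\CK\otimes\QQ_p/\ZZ_p)$.

Lift $x$ to a $\ov\ZZ_p$-point of $\CY^+$ and restrict $\CK$ to it. The differentials become zero, and we find that $\varpi^{-1}=0$ in $\ov\QQ_p/\ov\ZZ_p$. This is a contradiction.
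\end{proof}

\subsubsection*{The Bergman metric}

At infinite places we use the following case of Ohsawa's theorem \cite{Oh}. Let $U$ be a Stein manifold of dimension $n$, with a semipositive hermitian line bundle $A$. Let $z_1,\dots,z_n$ be holomorphic functions on $U$ that vanish at $x$, and let $e\in A_x$. Then there is a holomorphic $A$-valued $n$-form $G$ with
\begin{equation}\label{ohsawa}
G(x)=e\otimes dz_1\wedge\dots\wedge dz_n,\qquad\int_U\frac{|G|^2}{(1+|z|^2)^{n+1}}\le C_n\|e\|^2 .
\end{equation}

\begin{prop}\label{bergman}
Let $(\CX,\lb)$ be a polarized arithmetic variety, and let $\CX_1\to\CX$ be a normal projective model of $X$. Let $\CX_1\to\PP^R_{O_K}$ be a morphism that embeds $X$, and let $\mb$ be the pull-back of $\CO(1)$ with the Fubini--Study metric. For $k\ge1$, give
$$
W=H^0(\CX_1,\omega_{\CX_1}+k\CL+(n+1)\CM)
$$
its canonical $L^2$-norms. Then $W$ generates $N=\omega_X+kL+(n+1)M$. If $\nb$ is the Fubini--Study bundle of $\ov W$, then $\nb(c_n)$ is nef for a constant $c_n$ depending only on $n$.
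\end{prop}

\begin{proof}
Let $x\in X(\ov\QQ)$. Choose $n+1$ of the coordinates of $\PP^R$, say $\sigma_0,\dots,\sigma_n$, whose Jacobian
\begin{equation}\label{jac}
J=\sigma_0^{n+1}\,d(\sigma_1/\sigma_0)\wedge\dots\wedge d(\sigma_n/\sigma_0)\in H^0(\omega_X+(n+1)M)
\end{equation}
does not vanish at $x$. Permuting these coordinates changes $J$ only by a sign. Let $e\ne0$ lie in the fiber of $kL$ at $x$.

Fix a place $v$ of a field of definition of $x$ and $e$. Permute $\sigma_0,\dots,\sigma_n$ so that $|\sigma_0(x)|_v$ is largest, and put $z_i=\sigma_i/\sigma_0-\sigma_i(x)/\sigma_0(x)$.

If $v$ is finite, the sections $y_i=\sigma_0z_i$ are integral. Apply Lemma \ref{padic} to the base change of $\CX_1$, and multiply the result by $\sigma_0$. This gives $\|J(x)\otimes e\|_{\nb,v}\le\|e\|_v$.

If $v$ is infinite, apply \eqref{ohsawa} on $U=\{\sigma_0\ne0\}$. Since $\|\sigma_0\|^2\le C_n/(1+|z|^2)$, the section $G\sigma_0^{n+1}$ has $L^2$-norm at most $C_n\|e\|_v$. In particular it extends to $X_v(\CC)$. Thus $\|J(x)\otimes e\|_{\nb,v}\le C_n\|e\|_v$.

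Summing over $v$ gives $h_{\nb}(x)\ge k\,h_{\lb}(x)-c_n\ge-c_n$.
\end{proof}

\subsection{From nefness to a section}

\begin{prop}\label{section}
Let $X$ be smooth, projective and geometrically connected of dimension $n$, and let $N$ be very ample with $N^n=D$. Take two hermitian lattices in $H^0(X,N)$: one with an orthonormal $O_K$-basis, and an arbitrary one $\ov W$. Let $\nb_0$ and $\nb$ be their Fubini--Study bundles. Assume that $\nb$ is nef, and put
$$
S=1+\nb_0^{n+1}+\nb\cdot\nb_0^n .
$$
Then for every $j\ge j_0$ there is a section $s\in H^0(X_{\ov\QQ},jN)$, of multiplicity at most $j$ at every point, whose height with respect to $j\nb$ satisfies
$$
\hgt(s)\le CS+C_j .
$$
Here $j_0$ and $C$ depend only on $n,D$, and $C_j$ depends only on $n,D,j$.
\end{prop}

\begin{proof}
Use the orthonormal basis as coordinates; there are at most $D+n$ of them. Let $B_{0,v}$ and $B_v$ be the unit balls of the two lattices. In this proof, constants $C_v$ equal $1$ at finite places.

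\emph{Step 1: comparison of the lattices.} Let $F$ be the Chow form of $X$, and let $\|F\|_v$ be the maximum of its coefficients. By (D), $\sum_v\log\|F\|_v\le CS$. Put
$$
A_v=\sup_{u\in B_v}\|u\|_{0,v},\qquad\Phi_v=\sup_{u_i\in B_v}|F(u_0,\dots,u_n)|_v .
$$
The coefficients $F_\alpha(u)$ of $F(u,\cdot,\dots,\cdot)$ are forms of degree $D$ in $u$. They have no common zero $u\ne0$, because $X$ is irreducible and lies in no hyperplane. So they generate all forms of some bounded degree, and Cramer's rule gives
$$
\|u\|_{0,v}^D\le e^{c_v}\max_\alpha|F_\alpha(u)|_v,\qquad\sum_vc_v\le CS .
$$
Applying (D) to $\nb\cdot\nb_0^n$, we obtain $\sum_v\log A_v\le CS$. We also have $\sum_v\log\Phi_v=\nb^{n+1}+O(1)$ and $\Phi_v\le C_v\|F\|_vA_v^{(n+1)D}$. Hence
$$
0\le\nb^{n+1}\le CS .
$$

Write a point $x\in X(\ov K_v)$ with largest coordinate equal to $1$, and let $b$ be that coordinate function. The forms $u_i-u_i(x)b$ all vanish at $x$, so $F$ vanishes on them. It follows that
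$$
\sup_{u\in B_v}|u(x)|_v\ge a_v:=\frac{\Phi_v}{C_v\|F\|_vA_v^{(n+1)D-1}},\qquad\sum_v\log a_v\ge-CS .
$$
For finite $v$ the number $a_v$ lies in $|K_v^*|$, and it is $1$ for almost all $v$.

Replace $B_v$ by $B_v+a_vB_{0,v}$ at finite places. At infinite places, add the dual hermitian forms of these two balls. By the last display, the Fubini--Study metric is unchanged at finite places and decreases by a bounded factor at infinite places. So it stays nef, and heights of sections of $jN$ change by $O(j)$. We may therefore assume that
\begin{equation}\label{sandwich}
a_vB_{0,v}\subset B_v\subset C_vA_vB_{0,v}\quad\text{for all }v.
\end{equation}

\emph{Step 2: a lower bound for the determinant.} Let $\CY$ be the closure of $X$ in $\PP(W)$. Only finitely many Hilbert polynomials occur. Hence, for $j\ge j_0$, the module $R_j=H^0(\CY,\CO(j))$ is a quotient of $\mathrm{Sym}^jW$ and the higher cohomology vanishes. Let $\delta_j$ be its arithmetic degree for the quotient metrics.

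By Knudsen--Mumford \cite[Theorem 4]{KnM}, $\det R_j$ is a polynomial in $j$ of degree $n+1$, whose $(n+1)$-st difference is the dual of the line spanned by the Chow form. The isomorphisms expressing this commute with base change. In orthonormal coordinates, the logarithms of their archimedean norms are continuous functions on the compact complex Hilbert scheme, and so they are bounded. Interpolation and (D) give
$$
\delta_j=\binom{j-j_0}{n+1}\nb^{n+1}+\sum_{i=0}^np_i(j)\,\delta_{j_0+i}+O_j(1),
$$
where the $p_i$ are fixed polynomials of degree $n$.

For the standard lattice, $\delta_{j_0+i}$ is a height of the Hilbert point of $X$, which is $O(S)$ by (E). By \eqref{sandwich} the same bound holds for $\ov W$. Thus
\begin{equation}\label{delta}
\delta_j\ge\frac{j^{n+1}}{(n+1)!}\nb^{n+1}-Cj^nS-C_j .
\end{equation}

\emph{Step 3: choice of the section.} Supremum norms are bounded by quotient norms. So (B) gives a basis $s_i$ of $H^0(X_{\ov\QQ},jN)$ with $\sum_i\hgt(s_i)\le-\delta_j+C_j$. Rescale the $s_i$ of negative height by (A), and apply Lemma \ref{tele} to them, with $\lambda_i$ slightly less than $-\hgt(s_i)$. Since $j\nb-\qb$ is effective,
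$$
\sum_i\max\{-\hgt(s_i),0\}\le\frac{(j+n)^{n+1}}{(n+1)!}\nb^{n+1}.
$$
The main term cancels with that of \eqref{delta}, leaving
$$
\sum_i\max\{\hgt(s_i),0\}\le Cj^nS+C_j .
$$
After enlarging the constants, the $s_i$ of height less than $CS+C_j$ span a subspace of codimension at most $j^n/(2\,n!)$. Rescale them by (A).

The bundle $jN$ separates $j$-jets. Hence the sections having multiplicity greater than $j$ somewhere form a closed cone of codimension at least $\binom{n+j}{n}-n$. If $j_0$ is large, this cone does not contain our subspace. The cones vary in a bounded family, so they are defined by equations of degree at most $C_j$. Some combination of the chosen $s_i$, with integer coefficients bounded by $C_j$, therefore lies outside the cone. This is the required section.
\end{proof}

\subsection{Direct images}\label{direct}

Let $\Gamma$ be a component of the fiber over $v$ of a normal model of $X$. We write $|\cdot|_\Gamma$ for the absolute value attached to $\mathrm{ord}_\Gamma$ that extends $|\cdot|_v$. It applies to rational sections of rank one sheaves on the model by taking a generator at $\Gamma$.

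Let $P$ be a line bundle on $X$, and let $0\ne s\in H^0(rP)$. For $\sigma\in H^0(\omega_X+P)$, the quotient $\sigma^r/s$ is a rational $r$-canonical form. Define
$$
\|\sigma\|_{s,v}=\Bigl(\int_{X_v(\CC)}|\sigma^r/s|^{2/r}\Bigr)^{1/2}\quad(v\mid\infty),\qquad
\|\sigma\|_{s,v}=\sup_\Gamma|\sigma^r/s|_\Gamma^{1/r}\quad(v\nmid\infty).
$$
In the first formula the integrand is the volume form attached to $\sigma^r/s$. In the second, $\Gamma$ runs over the generically smooth fiber components above $v$ of all normal models over finite extensions of $K$.

\begin{prop}\label{hodge}
Let $T$ be a quasi-projective variety over $\ov\QQ$. Consider a smooth projective family over $T$ with connected fibers $X_\tau$, a line bundle $P$ on its total space, and a section $s$ of $rP$. Assume that $s|_{X_\tau}$ has multiplicity less than $r$ at every point, for every $\tau$.

Then for every $\varepsilon>0$ there is a constant $C$ such that, for all $\tau\in T(\ov\QQ)$, the space $H^0(\omega_{X_\tau}+P)$ has a basis whose members satisfy
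$$
\log\|\sigma\|_{s,v}\le c_v(\sigma),\qquad\sum_vc_v(\sigma)\le\varepsilon h_T(\tau)+C,
$$
with $c_v(\sigma)=0$ for almost all $v$.
\end{prop}

\begin{proof}
By noetherian induction it suffices to treat $\tau$ in a dense open subset of an irreducible $T$. By (E) we may also replace $T$ by a generically finite cover. In this proof, constants $C_v$ equal $1$ outside a fixed finite set of rational places.

\emph{Step 1: the Hodge bundle.} After such a replacement, the cover $y^r=s$ has a component with geometrically integral generic fiber. By weak semistable reduction \cite{AK}, after a further replacement this component has a projective birational model $f:Z\to\ov T$ with the following properties. The base is smooth, with a normal crossing boundary $B$. The morphism $f$ is toroidal and equidimensional, with reduced fibers. The boundary of $Z$ is $f^{-1}(B)$, and $Z$ has rational Gorenstein singularities.

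The sheaf $\CF=f_*\omega_{Z/\ov T}$ is locally free \cite[Theorem 2.6]{Ko}. It is weakly positive \cite[Theorem III]{Vi}: for $A$ ample and $a\ge1$, there is $b\ge1$ such that $\mathrm{Sym}^{ab}\CF\otimes A^{\otimes b}$ is generated by global sections over a dense open set.

Fix an integral model and a hermitian metric of $\CF$. If $\tau$ is in this open set and $0\ne\phi\in\CF_\tau^\vee$, then $\phi^{ab}$ is nonzero on one of finitely many fixed sections. Hence $\hgt(\phi)\ge-h_A(\tau)/a-C$. Take $a$ large. By (B), the space $\CF_\tau=H^0(\omega_{Z_\tau})$ has a basis of forms $\eta$ with
\begin{equation}\label{eta}
\sum_v\log\|\eta\|_v\le\varepsilon h_T(\tau)+C .
\end{equation}

Let $F_0$ and $F_1=F_0(y)$ be the function fields of $X_\tau$ and $Z_\tau$, over a number field containing the $r$-th roots of unity. The group $\mathrm{Gal}(F_1/F_0)$ is cyclic of order dividing $r$, and it acts on $H^0(\omega_{Z_\tau})$. The forms transforming like $y^{-1}$ are the $\sigma/y$, where $\sigma$ is a rational section of $\omega_{X_\tau}+P$ with $|\sigma^r/s|^{2/r}$ integrable. The multiplicity assumption makes $|s|^{-2/r}$ locally integrable. So these $\sigma$ are exactly the regular sections.

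The components $\sigma/y$ of the forms $\eta$ therefore give a spanning set. It remains to compare $\|\sigma\|_{s,v}$ with the model norm $\|\eta\|_v$.

\emph{Step 2: logarithmic coordinates.} The sheaf $\omega_{Z/\ov T}$ is the determinant of the sheaf of relative logarithmic differentials. Cover $Z$ by finitely many affine open sets $U$, each lying over an affine open set on which $\CF$ has a frame $\eta_i$ and $B$ has an equation $\delta$, such that
\begin{equation}\label{dlog}
\eta_i=u_i\,\frac{dg_1}{g_1}\wedge\dots\wedge\frac{dg_n}{g_n}\quad\text{on }U .
\end{equation}
Here the $u_i$ are regular on $U$ and the $g_k$ are invertible on $U\setminus\{\delta=0\}$. Since $Z$ is projective, every point of $Z$ with values in a valued extension of $(K,v)$ lies in some $U$ and has affine coordinates there bounded by $C_v$.

\emph{Step 3: infinite places.} Let $\lambda_v\ge0$ be a local height for $B$. On the bounded part of $U\cap Z_\tau$ we have $\bigl|\log|g_k|\bigr|\le C(1+\lambda_v(\tau))$. The map $(g_1,\dots,g_n)$ has bounded degree on $Z_\tau$. Integrating \eqref{dlog} gives
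$$
\|\sigma\|_{s,v}^2\le\|\eta\|_{L^2}^2\le C\,\|\eta\|_v^2\,(1+\lambda_v(\tau))^n .
$$
The logarithm of the last factor is at most $\varepsilon\lambda_v(\tau)+C_\varepsilon$, and $\sum_v\lambda_v(\tau)\le C(h_T(\tau)+1)$.

\emph{Step 4: finite places.} Fix $\Gamma$, and take \'etale coordinates $z_1,\dots,z_n$ at its generic point. The dual derivations satisfy $|\partial_ig|_\Gamma\le|g|_\Gamma$ on $F_0$. Trivialize $P$ at the generic point of $X_\tau$. Let $\|\cdot\|$ be the maximum of the extensions $|\cdot|_w$ of $|\cdot|_\Gamma$ to $F_1$.

Each Galois eigencomponent $by^k$ of $g\in F_1$, where $b\in F_0$, has norm at most $|r|_v^{-1}\|g\|$. Also
$$
\partial_i(by^k)=by^k\Bigl(\frac{\partial_ib}{b}+\frac kr\,\frac{\partial_is}{s}\Bigr).
$$
Hence $\|\partial_ig\|\le|r|_v^{-2}\|g\|$. The derivation thus extends to the product of the completions of $F_1$, where it kills idempotents. So $|\partial_ig|_w\le|r|_v^{-2}|g|_w$ for each $w$.

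Write $\eta=g\,dz_1\wedge\dots\wedge dz_n$. Applying \eqref{dlog} at the $(F_1,w)$-valued point of $Z$ gives $|g|_w\le C_v|r|_v^{-2n}\|\eta\|_v$. Taking the eigencomponent, we obtain
$$
\|\sigma\|_{s,v}\le C_v|r|_v^{-2n-1}\|\eta\|_v .
$$
Together with Step 3 and \eqref{eta}, this proves the proposition after $\varepsilon$ is adjusted.
\end{proof}

\subsection{Proof of Theorem \ref{small}}\label{proofsmall}

\subsubsection*{Reductions}

Replace $\lb$ by $m\lb$. This changes $E$ by a bounded factor and leaves $\mu_v$ unchanged. Put
$$
H=2\omega_X+L,\qquad P=\omega_X+L,\qquad q=2n+3,
$$
$$
N=qP=\omega_X+(n+2)L+(n+1)H .
$$
The bundle $N-H$ is globally generated by Kodaira vanishing and Castelnuovo--Mumford regularity, so $N$ is very ample. By the Khovanskii--Teissier inequalities, all intersection numbers of $H$ and $L$ are bounded.

By the reduced fiber theorem \cite{BLR}, there is a finite extension $K'$ such that the normalization $\CX'$ of $\CX_{O_{K'}}$ has reduced fibers. Over the regular locus of $\CX$, the scheme $\CX_{O_{K'}}$ is Gorenstein, and $\omega_{\CX'}$ is the pull-back of $\omega$ multiplied by the conductor. Thus passing to $\CX'$ does not increase $\wb\cdot\lb^n$, and
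$$
H^0(\CX',2\omega_{\CX'}+\CL)\subset H^0(\CX,2\omega+\CL)\otimes O_{K'} .
$$
So we may assume that $\CX$ has reduced fibers. Then it stays normal under further extensions of $K$.

Put $V=H^0(\CX,2\omega+\CL)$. Its norms are $\|\sigma\|_v=\max_{\Gamma\mid v}|\sigma|_\Gamma$ at finite places and $\|\sigma\|_v=\int|\sigma|\,d\mu_v$ at infinite places. Let $t_0$ be the infimum of the $t\ge0$ for which $V\otimes\ov\ZZ$ contains a basis of $V_{\ov\QQ}$ with all archimedean norms at most $e^t$. Fix such a basis $\sigma_0,\dots,\sigma_R$ with $t=t_0+1$, and enlarge $K$ so that it lies in $V$. Put
$$
S=1+t+E .
$$

\subsubsection*{Three nef line bundles}

Let $\CX_1$ be the normalized graph of $(\sigma_0:\dots:\sigma_R)$, and let $\mb$ be the Fubini--Study bundle on it. Its generic fiber is $H$. With $\rho=(\sum|\sigma_i|^2)^{1/2}$ we have $\int\rho\,d\mu_v\le Ce^t$. Lemma \ref{jensen} and Jensen's inequality give
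\begin{equation}\label{ML}
0\le\mb\cdot\lb^n\le(2\wb+\lb)\cdot\lb^n+L^n(t+C)\le CS .
\end{equation}
By Lemma \ref{dom}, the subvariety $X\subset\PP^R$ has height $\mb^{n+1}\le CS$.

Next apply Proposition \ref{bergman} with $k=n+2$. Scale the norms of $\ov W$ by $e^{-c_n}$, so that $\nb$ is nef. Since the $\sigma_i$ are integral, $W\subset H^0(\CX,q\omega+q\CL)$. Let $\beta$ be the supremum of $|w|$ over the unit ball of $\ov W$ at $v$, so that the metric of $\nb$ is $|\cdot|/\beta$. Then
\begin{equation}\label{betafin}
\beta\le1\quad\text{at every fiber component }\Gamma\text{ of }\CX .
\end{equation}
At an infinite place, summing over an orthonormal basis gives $\int\beta^2\rho^{-(q-1)}d\mu_v\le C$. By H\"older's inequality,
\begin{equation}\label{betainf}
\int\beta^{2/q}d\mu_v\le\Bigl(\int\beta^2\rho^{-(q-1)}d\mu_v\Bigr)^{1/q}\Bigl(\int\rho\,d\mu_v\Bigr)^{(q-1)/q}\le Ce^t .
\end{equation}
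Lemma \ref{jensen} now gives $\nb\cdot\lb^n\le CS$.

The third bundle is a reference metric on $N=q(H-\omega_X)$. Stratify the Hilbert scheme of smooth $X\subset\PP^R$ into finitely many affine pieces. On each piece we can choose a basis $x_i$ of $H^0(N)$, a section $\theta$ of $eH-N$ that is nonzero on each fiber, and forms $G_i$ of degree $e$ with regular coefficients, such that $x_i\theta=G_i(\sigma_0,\dots,\sigma_R)$.

Let $\nb_0$ be the Fubini--Study bundle of the basis $x_i$. By (E), the coefficients of the $G_i$ at our $X$ have height at most $CS$. So $\hgt(\theta)\le CS$ with respect to $e\mb-\nb_0$, and (C) gives $\nb_0\cdot\lb^n\le CS$. By Lemma \ref{dom},
\begin{equation}\label{all}
(\mb+\nb+\nb_0)^{n+1}\le CS .
\end{equation}
This bounds every mixed intersection number of the three bundles.

\subsubsection*{The contraction}

Let $j$ be large and put $r=jq$. Constants $C$ below are independent of $j$. By Proposition \ref{section} and \eqref{all}, there is a section $s\in H^0(rP)$ with multiplicities at most $j<r$ and
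$$
|s|\le\|s\|_v\,\beta^j,\qquad\hgt(s)\le CS+C_j .
$$
By (C) and \eqref{all}, the divisor of $s$ has height at most $C_jS$ in $\PP^R$.

The pairs $(X,\dv(s))$ that can occur belong to finitely many families as in Proposition \ref{hodge}, with $P=\CO(1)-\omega_X$, parametrized by strata of a Hilbert scheme. By (E), our pair has parameter of height at most $C_jS$. Scaling $s$ does not affect the sums over all places. So we obtain a basis of $H^0(H)$ over $\ov\QQ$ whose members $\sigma$ satisfy
$$
\sum_vc_v(\sigma)\le S/j+C_j .
$$

At finite places, \eqref{betafin} gives $\|\sigma\|_v\le\|\sigma\|_{s,v}\|s\|_v^{1/r}$. At infinite places, the Cauchy--Schwarz inequality and \eqref{betainf} give
$$
\|\sigma\|_v\le\Bigl(\int\frac{|\sigma|^2}{|s|^{2/r}}d\mu_v\Bigr)^{1/2}\Bigl(\int|s|^{2/r}d\mu_v\Bigr)^{1/2}\le C\,\|\sigma\|_{s,v}\|s\|_v^{1/r}e^{t/2}.
$$
Therefore $\hgt(\sigma)\le t/2+CS/j+C_j$. By (A) and the definition of $t_0$,
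$$
t-1\le\frac t2+\frac Cj\,(1+t+E)+C_j .
$$
Taking $j$ large in terms of $C$ and $\varepsilon$, we obtain $t\le\varepsilon E+C_\varepsilon$. This proves Theorem \ref{small}. \qed

\medskip

Insert this bound in \eqref{ML} and undo the reductions. Under the assumptions of the theorem we get
\begin{equation}\label{lower}
(2\wb+m\lb)\cdot\lb^n\ge-C(E+1),
\end{equation}
with $C$ independent of $K$.

\section{Boundedness}

We now deduce Theorems \ref{finite} and \ref{RR}. Throughout, $(\CX,\lb)$ is in $\CP(n,c)$ and constants depend only on $n$ and $c$. The degree $[K:\QQ]$ and the number $E$ are bounded. The field is no longer enlarged.

\subsection{Proof of Theorem \ref{finite}}

\subsubsection*{The field and the generic fiber}

Put $m=2+\binom{3n+1}{n}$. By \eqref{lower}, $\wb\cdot\lb^n$ is bounded below. So $|d_K|$ is bounded above, and by Hermite's theorem we may fix $K$.

Let $V=H^0(\CX,2\omega+m\CL)$. A nonzero linear form $V\to O_K$ takes a nonzero algebraic integer as its value on some section given by Theorem \ref{small}. Hence the first minimum of the dual lattice is bounded below. By Mahler's transference theorem, $V$ itself contains a $K$-basis $\sigma_0,\dots,\sigma_R$ with bounded $L^1$-norms. In the same way we obtain a basis $\sigma'_0,\dots,\sigma'_{R'}$ for $m+1$.

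Let $\mb$ and $\mb'$ be the Fubini--Study bundles of these bases. Lemmas \ref{jensen} and \ref{dom} give
\begin{equation}\label{MM}
\mb\cdot\lb^n\le C,\qquad\mb'\cdot\lb^n\le C,\qquad(\mb+\mb')^{n+1}\le C .
\end{equation}
Thus $X\subset\PP^R_K\times\PP^{R'}_K$ has bounded degree and height. By Northcott's theorem we may fix it. This fixes $L=\CO(-1,1)$ and its rational section $\ell=\sigma'_0/\sigma_0$.

\subsubsection*{Orders along the fibers}

Number the $\sigma_i$ so that $z=(\sigma_0:\dots:\sigma_n):X\dashrightarrow\PP^n$ is dominant, and let $J$ be the Jacobian \eqref{jac}. We use the fact that the pull-back of the canonical sheaf under a generically \'etale morphism of regular flat $O_K$-schemes is contained in the canonical sheaf of the source.

At a prime divisor of $\CX$, permute $\sigma_0,\dots,\sigma_n$ so that $\sigma_0$ has least order. Then $J/\sigma_0^{n+1}$ is the pull-back of a local generator of $\omega_{\PP^n}$. Hence $J$ is a regular section of $\omega+(n+1)(2\omega+m\CL)$. Moreover, the integral
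$$
\int|J|^2\bigl(|\sigma_0|^2+\dots+|\sigma_n|^2\bigr)^{-n-1}d\mu_v
$$
is a constant multiple of $\deg z$, which is fixed.

Let $g$ be one of $\sigma_0,\sigma'_0,J$. Jensen's inequality gives $\int\log|g|\,d\mu_v\le C$, and so $\lb^n\cdot\dv(g)\le C$. Horizontal components contribute nonnegatively. A fiber component over $p$ contributes at least $\log p/[K:\QQ]$, because $\CL$ is ample. Therefore
\begin{equation}\label{orders}
0\le\mathrm{ord}_\Gamma(g)\le C/\log p\quad\text{for every component }\Gamma\text{ over }p .
\end{equation}
In particular $\mathrm{ord}_\Gamma(\ell)$ is bounded, and it is zero for large $p$.

\subsubsection*{The components of the fibers}

We show that, over each prime, the valuations $\mathrm{ord}_\Gamma$ of the fixed field $K(X)$ lie in a fixed finite set. Following Zariski, we reach them by blowing up their centers.

Put $\CY_0=\PP^n_{O_K}$. Let $Z_i\subset\CY_i$ be the center of $\mathrm{ord}_\Gamma$. If $Z_i$ is not a divisor, let $\CY_{i+1}$ be the blow-up of $\CY_i$ along $Z_i$. By induction, $\CY_i$ is regular at the generic point of $Z_i$. At each step a generator of the canonical sheaf acquires a zero along the exceptional divisor. So the number of steps is at most $\mathrm{ord}_\Gamma(J)$, which is bounded by \eqref{orders}.

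Suppose that $\CY_i$ is fixed, and fix a very ample $\CB$ on it. Take a model dominating both $\CX$ and $\CY_i$, and let $\widetilde\Gamma$ be the strict transform of $\Gamma$. Put $e=\dim Z_i$. The bundle $\CL$ is nef and big on $\widetilde\Gamma$, so it has degree at least one on the generic fiber of $\widetilde\Gamma\to Z_i$. Since $\CB$ and $\CL$ are nef on the whole special fiber,
$$
\deg_\CB Z_i\le\CB^e\cdot\CL^{n-e}\cdot\widetilde\Gamma\le B^e\cdot L^{n-e}.
$$
The right side is computed on the generic fiber and depends only on fixed data. The residue field is finite, so there are finitely many possibilities for $Z_i$.

Thus only finitely many sequences of blow-ups occur over each prime. The last center is a divisor, and it determines the restriction of $\mathrm{ord}_\Gamma$ to $K(\PP^n)$ up to scaling. This restriction has finitely many extensions to $K(X)$, which proves the claim.

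For large $p$ no blow-up occurs, by \eqref{orders}, and the restriction is a Gauss valuation. Since $X$ is geometrically irreducible, the Gauss valuation has a unique extension to $K(X)$ outside a fixed finite set of primes.

Consequently there are finitely many possibilities for the set of all prime divisors of $\CX$, viewed as valuations of $K(X)$, together with the orders of $\ell$ along them. These data determine
$$
H^0(\CX,k\CL)=\{g\in K(X):\dv(g)+k\dv(\ell)\ge0\}
$$
for every $k$. Since $\CL$ is ample, they determine $(\CX,\CL)$. \qed

\subsection{Proof of Theorem \ref{RR}}

By the preceding proof, we may fix $K$, $(\CX,\CL)$, the bundles $\mb$, $\mb'$ and the identification $L=M'-M$. Only the metric of $\lb$ varies, and \eqref{MM} holds. Now $m\ge2$ is arbitrary. The lattice $V_m=H^0(\CX,\omega+m\CL)$ has rank $O(m^n)$. We give it the maximum of the $L^2$-norms at the infinite places.

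\subsubsection*{The upper bound}

Choose $s_1,s_2,\dots$ in $V_m$ successively of least norm, subject to being linearly independent over $K$. Let $s_1,\dots,s_p$ be those of norm at most one, and write their norms as $e^{-\lambda_i}$. We may assume that $p\ge1$. The usual bound for lattice points by successive minima gives
$$
\hhat(\omega+m\lb)\le\sum_i\lambda_i+Cm^n\log m .
$$

Form $\qb$ as in Lemma \ref{tele}, and put $\ab=\qb+n\mb$. Then $(n+1)!\sum\lambda_i\le\ab^{n+1}$. The function $\gamma=\max_ie^{\lambda_i}|s_i|$ satisfies $\int\gamma^2d\mu_v\le p$. So Lemma \ref{jensen} and \eqref{MM} give
$$
\ab\cdot\lb^n\le m\,\lb^{n+1}+C\log m .
$$
On the generic fiber we have $A\cdot L^{n-1}\le Cm$.

Put $\vartheta=(\log m)/m$ and $\Lambda=\lb(\vartheta)^{n+1}=\lb^{n+1}+(n+1)\vartheta L^n$. Then $\vartheta\le\Lambda$ and $\ab\cdot\lb(\vartheta)^n\le m(\Lambda+C\vartheta)$. For nef hermitian line bundles the arithmetic Hodge index theorem gives $\ab^{n+1}(\bb^{n+1})^n\le(\ab\cdot\bb^n)^{n+1}$; see \cite{Ik}. Hence
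$$
\ab^{n+1}\le m^{n+1}\frac{(\Lambda+C\vartheta)^{n+1}}{\Lambda^n}\le m^{n+1}\bigl(\lb^{n+1}+C'\vartheta\bigr).
$$
This is the upper bound.

\subsubsection*{A reference metric}

Fix a smooth positively curved metric $\lb_0$ on $\CL$ such that the section ring of $\CL$ is generated by sections of supremum norm at most one. Let $\chat_0(m)$ and $\chat(m)$ be the Euler characteristics of $V_m$ for the $L^2$-norms of $\lb_0$ and $\lb$. For the lower bound we may assume that $m$ is large.

The module $\bigoplus V_m$ is finitely generated over the section ring. So, for $\lb_0$, each $V_m$ is generated by sections of bounded norm. By Minkowski's second theorem, $\chat_0(m)\ge\hhat(\omega+m\lb_0)-Cm^n\log m$. Multiply the small sections of $(m-a)\lb_0$ by a fixed nonzero element of some $V_a$, and apply the Hilbert--Samuel formula \cite[Theorem 8]{GS} to the fixed bundle $\lb_0$. We obtain
\begin{equation}\label{chi0}
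\chat_0(m)\ge\frac{m^{n+1}}{(n+1)!}\lb_0^{n+1}-Cm^n\log m .
\end{equation}

Write the metric of $\lb$ at $v$ as $e^{-u_v}\|\cdot\|_0$, and put
$$
\nu=c_1(\lb_0)^n,\qquad\CE(u_v)=\sum_{i=0}^n\int u_v\,c_1(\lb)^ic_1(\lb_0)^{n-i}.
$$
Then $\sum_{v\mid\infty}\CE(u_v)=\lb^{n+1}-\lb_0^{n+1}$ is bounded. By Dirichlet's theorem, after applying the automorphism of $\CL$ given by a unit, each $\CE(u_v)$ is bounded.

Both $\lb_0$ and $\mb'-\mb$ are fixed metrized extensions of $L$. So \eqref{MM} gives $\lb_0\cdot\lb^n\le C$. Applying Lemma \ref{dom} to $\lb+\lb_0$, we get $\lb\cdot\lb_0^n\le C$, that is, $\sum_{v\mid\infty}\int u_v\,\nu\le C$. On the other hand, $(n+1)\int u_v\,\nu\ge\CE(u_v)$ by concavity of $\CE$. Thus each $\int u_v\,\nu$ is bounded. Since $u_v$ is plurisubharmonic with respect to a fixed form, $\sup u_v\le C$.

\subsubsection*{The lower bound}

Fix $v$. Let $u_t$, for $0\le t\le1$, be the weak geodesic from $0$ to $u_v$ \cite{Cx}, and let $\dot u$ be its initial velocity. The function $u_t$ is convex in $t$, and $\CE(u_t)$ is affine with slope $(n+1)\int\dot u\,\nu$. Hence
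$$
\dot u\le u_v\le C,\qquad(n+1)\int\dot u\,\nu=\CE(u_v),\qquad\int|\dot u|\,\nu\le C .
$$

Let $G_t$ be the Gram matrix of a basis of $H^0(X_v,\omega_X+mL)$ for the $L^2$-norm of $u_t$. By Berndtsson's theorem, $-\frac12\log\det G_t$ is convex; see \cite{Be}, and \cite{BF} for weak geodesics. Its derivative at $0$ is $m\int\dot u\,\nu_m$, where $\nu_m$ is the Bergman measure of $\omega_X+mL$ for the fixed metric $\lb_0$. By the Bergman kernel expansion \cite{MM}, $\nu_m=\frac{m^n}{n!}(1+O(1/m))\,\nu$. Therefore
$$
-\frac12\log\frac{\det G_1}{\det G_0}\ge\frac{m^{n+1}}{(n+1)!}\CE(u_v)-Cm^n .
$$
Summing over $v$ and using \eqref{chi0}, we obtain
$$
\chat(m)\ge\frac{m^{n+1}}{(n+1)!}\lb^{n+1}-Cm^n\log m .
$$
Minkowski's theorem gives $\hhat(\omega+m\lb)\ge\chat(m)-Cm^n$, which finishes the proof. \qed

\end{document}
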